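\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=30truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ker}{\mathrm{Ker}\,}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bs}{\backslash}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
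\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Twisted Jacquet modules for the general linear groups]{Twisted Jacquet modules for the general linear groups\\ along arbitrary unipotent subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{LP}, Liu--Prasad determined which characters of unipotent subgroups occur in an irreducible generic representation of a $p$-adic general linear group.
We solve this problem without the assumption of genericity.
To every irreducible representation we attach an explicit semisimple conjugacy class of matrices, and we prove that an irreducible representation of a unipotent subgroup occurs as a quotient exactly when its coadjoint orbit lies in the projection of this class.
We also give a formula for the multiplicities, and we decide the non-vanishing of every unipotent Fourier coefficient on the discrete automorphic spectrum of $\GL_n$.
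\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\pi$ be an irreducible smooth representation of $\GL_n$ over a $p$-adic field, let $N$ be a unipotent subgroup, and let $\theta$ be a character of $N$.
A basic question is whether the twisted Jacquet module $\pi_{N,\theta}$ is nonzero.
Its global counterpart, the non-vanishing of a Fourier coefficient of automorphic forms, comes up whenever a Rankin--Selberg integral is unfolded.
\par

Most of the known results concern special pairs $(N,\theta)$. They were obtained
\begin{itemize}
\item for the highest degenerate Whittaker model by Zelevinsky \cite{Z};
\item for the models attached to maximal nilpotent orbits by M{\oe}glin--Waldspurger \cite{MW1};
\item for all generalized Whittaker models by Gomez--Gourevitch--Sahi \cite{GGS};
\item for the Shalika unipotent subgroup of $\GL_{2n}$ by Harshitha--Venketasubramanian \cite{HV} and Deng \cite{D}.
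\end{itemize}
Globally, the top Fourier coefficients of the discrete spectrum of $\GL_n$ were found by Ginzburg \cite{Gi} and Jiang--Liu \cite{JL}.
Tsiokos \cite{Ts} studied coefficients along arbitrary unipotent subgroups of $\GL_n$, and showed that successive Fourier expansions rewrite each of them in terms of degenerate Whittaker coefficients.
For the coefficients attached to Whittaker pairs, a reduction of this kind on any reductive group is given in \cite{GGKPS}.
\par

The local question for arbitrary $(N,\theta)$ was taken up recently by Liu--Prasad \cite{LP}.
They proved that if $\pi$ is \emph{generic}, then $\pi_{N,\theta}$ vanishes only when the vanishing of an ordinary Jacquet module forces it to.
They also studied the restriction of any irreducible representation to a Borel subgroup, at the level of Grothendieck groups.
\vskip 10pt

Here we answer the question for all irreducible $\pi$ and all $(N,\theta)$, in characteristic zero.
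For non-generic representations the answer has a different nature.
It is the existence of a rational point on an explicit variety, and the solvability of any polynomial equation occurs in this way (Example \ref{ex_dioph}).

\subsection{Main results}
Let $F$ be a finite extension of $\Q_p$ with a non-trivial additive character $\psi$.
A unipotent subgroup of $\GL_n(F)$ means a group $N=\exp\fn$, where $\fn\subset M_n(F)$ is a Lie $F$-subalgebra consisting of nilpotent matrices.
Its smooth characters are
\[
\psi_f(\exp x)=\psi(f(x)),
\]
where $f\in\fn^*$ vanishes on $[\fn,\fn]$.
More generally, the irreducible smooth representations $\tau$ of $N$ are classified by coadjoint orbits $\cO_\tau\subset\fn^*$.
For $X\in M_n(F)$, we write $X|_\fn$ for the linear form $x\mapsto\tr(Xx)$ on $\fn$.
\par

Let $\pi=Z(\Delta_1+\dots+\Delta_r)$ be an irreducible representation of $\GL_n(F)$ in the Zelevinsky classification.
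Suppose that the segment $\Delta_i$ consists of $l_i$ cuspidal representations of $\GL_{d_i}(F)$.
Choose pairwise distinct monic irreducible polynomials $P_1,\dots,P_r\in F[t]$ with $\deg P_i=d_i$.
We let $\cO_\pi\subset M_n(F)$ be the conjugacy class of the multiplication by $t$ on
\[
\bigoplus_{i=1}^r \bigl(F[t]/(P_i)\bigr)^{\oplus l_i}.
\]

\begin{thm}[Theorems \ref{main1}, \ref{main2}]\label{main}
Let $\pi$ be an irreducible representation of $\GL_n(F)$, and let $N=\exp\fn$ be a unipotent subgroup.
\begin{enumerate}
\item We have $\pi_{N,\psi_f}\neq0$ if and only if $f=X|_\fn$ for some $X\in\cO_\pi$.
\item For an irreducible smooth representation $\tau$ of $N$, we have $\Hom_N(\pi,\tau)\neq0$ if and only if $X|_\fn\in\cO_\tau$ for some $X\in\cO_\pi$.
\item If $N$ is upper triangular, then
\[
\dim\pi_{N,\psi_f}=\sum_{\bk}c_\bk(\fn,f)\dim\pi_{\bk}.
\]
Here $\bk$ runs over the compositions of $n$, the space $\pi_\bk$ is the degenerate Whittaker module of type $\bk$, and $c_\bk(\fn,f)$ is the number of $N$-orbits in an explicit set which does not involve $\pi$.
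\end{enumerate}
\end{thm}

Thus the orbit method gives the exact branching law from $\GL_n(F)$ to its unipotent subgroups.
No closure is taken, and there is no condition on $p$, on the ramification of $\pi$, or on its unitarity.
The wave front orbit of $\pi$ gives only a necessary condition in general (Corollary \ref{cor_nilp}).
\par

The same method applies over a number field.

\begin{thm}[Theorem \ref{main3}]\label{main_global}
Let $F$ be a number field, and let $\Pi$ be the discrete automorphic representation of $\GL_{dl}(\A)$ attached to a cuspidal representation of $\GL_d(\A)$.
Then $\Pi$ has a nonzero $(N,\psi_f)$-Fourier coefficient if and only if $f=X|_\fn$ for some $X\in M_{dl}(F)$ such that $F[X]$ is a field of degree $d$ over $F$.
\end{thm}

The proofs consist of three steps.
\begin{description}
\item[Step 1] Show that twisted Jacquet modules, Fourier coefficients and conjugacy classes of matrices obey one and the same expansion rule.
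\item[Step 2] Show that this rule reduces every $(N,\psi_f)$ to the degenerate Whittaker characters.
\item[Step 3] Compare $\pi$ with $\cO_\pi$ on these finitely many characters.
\end{description}

\subsection{Reduction}
The rule in Step 1 is the Fourier expansion along a unipotent group normalized by $N$.
It is a form of Mackey theory, and it contains the exchange of roots of Ginzburg--Rallis--Soudry \cite{GRS}.
We call a function of $(\fn,f)$ \emph{additive} if it obeys this rule.
\par

In Step 2 we expand one row at a time, as in the Bernstein--Zelevinsky filtration \cite{BZ1}, the Piatetski-Shapiro--Shalika expansion, and \cite{Ts}.
The terms which survive are indexed by the Krylov flags of the matrices $X$ with $X|_\fn=f$ (Proposition \ref{decomp}).
These flags are familiar from linear control theory \cite{Ka}, and those generated by a single cyclic vector are used, in the dual form, in \cite{LP}.
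The coefficients in the resulting formula are the same for all additive functions.
This is what allows us to pass between representations and matrices.

\subsection{Degenerate Whittaker models}
For Step 3 we need all degenerate Whittaker models of $\pi$, and not only the highest one.
Proposition \ref{whittaker} says that $Z(\Delta_1+\dots+\Delta_r)$ has each such model that $Z(\Delta_1)\times\dots\times Z(\Delta_r)$ has.
The proof finds a term in the derivative of the character formula which cannot cancel.
The condition obtained is the existence of a matrix of zeros and ones with given row sums and weighted column sums.
The same condition describes the filtrations with cyclic quotients on the $F[t]$-module defining $\cO_\pi$.

\subsection{Organization}
Section \ref{sec.statements} contains the precise statements and two examples.
Steps 1 and 2 are carried out in Sections \ref{sec.additive} and \ref{sec.krylov}, respectively.
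The local theorems are proven in Section \ref{sec.local}, and the global one in Section \ref{sec.global}.

\subsection*{Notation}
Throughout, $F$ is a field of characteristic zero.
In the \emph{local case}, $F$ is a finite extension of $\Q_p$, $\psi$ is a non-trivial character of $F$, and representations are smooth and complex.
In the \emph{global case}, $F$ is a number field with adele ring $\A$, and $\psi$ is a non-trivial character of $F\bs\A$.
For a unipotent group $N$, we give $[N]=N(F)\bs N(\A)$ the volume one.
\par

We put $G=\GL_n(F)$, $\fg=M_n(F)$ and $V=F^n$, with the standard basis $e_1,\dots,e_n$.
Let $B\subset G$ be the upper triangular subgroup, and $U=\exp\fu$ its unipotent radical.
Dimensions and cardinalities take values in $\Z_{\geq0}\cup\{\infty\}$.
A sum of such values is the supremum of its finite subsums, and $0\cdot\infty=0$.

\section{Statements of the main results}\label{sec.statements}

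\subsection{Pairs}
A \emph{pair} $\eta=(\fn,f)$ consists of a Lie subalgebra $\fn\subset\fg$ of nilpotent matrices and a linear form $f$ on $\fn$ vanishing on $[\fn,\fn]$.
The group $G$ acts on pairs by conjugation.
By Engel's theorem, every pair is conjugate to one with $\fn\subset\fu$.
We attach to $\eta$ the affine space
\[
\cA(\eta)=\{X\in\fg \;|\; X|_\fn=f\}.
\]
In the local case, for a representation $\pi$ of $G$, we write $\pi_\eta=\pi_{N,\psi_f}$ for the largest quotient of $\pi$ on which $N$ acts by $\psi_f$.
In the global case, for an automorphic form $\phi$ on $\GL_n(\A)$, we put
\[
\phi_\eta(g)=\int_{[N]}\phi(ug)\psi_f(u)^{-1}du.
\]

Let $\bk=(k_1,\dots,k_s)$ be a composition of $n$, i.e., a sequence of positive integers with sum $n$, and let $I(\bk)=\{k_1,k_1+k_2,\dots,n\}$ be its set of partial sums.
The \emph{degenerate Whittaker pair} of type $\bk$ is
\[
w_\bk=(\fu,f_\bk),\qquad f_\bk(x)=\sum_{1\le i<n,\ i\notin I(\bk)}x_{i,i+1}.
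\]
We abbreviate $\pi_{w_\bk}$ to $\pi_\bk$.

\subsection{The Zelevinsky classification}\label{sec.zel}
Suppose that we are in the local case, and put $\nu=|\det|$.
A \emph{segment} is a set
\[
\Delta=[a,b]_\rho=\{\rho\nu^a,\rho\nu^{a+1},\dots,\rho\nu^b\},
\]
where $\rho$ is an irreducible unitary cuspidal representation of some $\GL_d(F)$, and $a,b$ are real numbers with $b-a\in\Z_{\ge0}$.
Its \emph{degree} is $d$, its \emph{length} is $b-a+1$, and its \emph{end} is $\rho\nu^b$.
Let $Z(\Delta)$ be the socle of $\rho\nu^a\times\dots\times\rho\nu^b$.
Zelevinsky \cite{Z} attached to each multisegment $\mm=\Delta_1+\dots+\Delta_r$ an irreducible subquotient $Z(\mm)$ of
\[
\zeta(\mm)=Z(\Delta_1)\times\dots\times Z(\Delta_r),
\]
and showed that every irreducible representation is obtained exactly once.
\par

We write $\Delta_i=[a_i,b_i]_{\rho_i}$, with degree $d_i$ and length $l_i$.
For $\pi=Z(\mm)$, the class $\cO_\pi$ is defined as in the introduction.
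Everything below holds for each choice of the polynomials $P_i$.
Note that $P_i\neq P_j$ is required for $i\ne j$ even when $\Delta_i=\Delta_j$.

\subsection{Definition of $c_\bk(\eta)$}\label{sec.def_c}
For $X\in\fg$, we define subspaces $W_i=W_i(X)$ of $V$ by $W_0=0$ and, for $0\le i<n$,
\begin{equation}\label{eq:krylov}
W_{i+1}=
\begin{cases}
W_i+XW_i&\text{if } XW_i\not\subset W_i,\\
W_i+Fe_j&\text{if } XW_i\subset W_i,
\end{cases}
\end{equation}
where $j$ is the least index with $e_j\notin W_i$.
Since $XW_{i-1}\subset W_i$, induction shows that $\dim W_i=i$.
We call $W_\bullet(X)$ the \emph{Krylov flag} of $X$. Set
\[
\fu_X=\{x\in\fg\;|\; xW_i\subset W_{i-1}\text{ for }1\le i\le n\},\qquad \xi(X)=(\fu_X,X|_{\fu_X}).
\]
The \emph{type} of $X$ is the composition $\bk$ with $I(\bk)=\{i\ge1\;|\;XW_i\subset W_i\}$.
\par

Choose $v_i\in W_i\setminus W_{i-1}$ in such a way that $v_{i+1}=Xv_i$ for $i\notin I(\bk)$.
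In this basis, the only nonzero entries of $X$ below the diagonal are the ones in the positions $(i+1,i)$ with $i\notin I(\bk)$, and they equal $1$.
Hence $\xi(X)$ is a pair conjugate to $w_\bk$.
The second case of \eqref{eq:krylov} depends only on the standard flag, so that $\xi(bXb^{-1})=b\cdot\xi(X)$ for $b\in B$.

\begin{defi}
Let $\eta=(\fn,f)$ be a pair with $\fn\subset\fu$.
We define $c_\bk(\eta)$ to be the number of $N$-orbits in the set
\[
\{\xi(X)\;|\;X\in\cA(\eta)\text{ is of type }\bk\}.
\]
\end{defi}

\subsection{Main results}
The first two theorems concern the local case.

\begin{thm}\label{main1}
Let $\pi$ be an irreducible representation of $G$.
\begin{enumerate}
\item For any pair $\eta$, we have $\pi_\eta\ne0$ if and only if $\cO_\pi\cap\cA(\eta)\ne\emptyset$.
\item Let $\tau$ be an irreducible representation of a unipotent subgroup $N=\exp\fn$.
Then $\Hom_N(\pi,\tau)\ne0$ if and only if $X|_\fn\in\cO_\tau$ for some $X\in\cO_\pi$.
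\end{enumerate}
\end{thm}

\begin{thm}\label{main2}
Let $\eta=(\fn,f)$ be a pair with $\fn\subset\fu$.
For every smooth representation $\pi$ of $G$,
\[
\dim\pi_\eta=\sum_\bk c_\bk(\eta)\dim\pi_\bk.
\]
Moreover, $Z(\mm)_\eta$ is nonzero (resp.~finite dimensional) if and only if $\zeta(\mm)_\eta$ is.
\end{thm}

In the global case, the discrete spectrum was classified by M{\oe}glin--Waldspurger \cite{MW2}.
Its irreducible constituents are the spaces $\Pi(\rho,l)$, where $n=dl$ and $\rho$ is a unitary cuspidal automorphic representation of $\GL_d(\A)$.
The space $\Pi(\rho,l)$ is spanned by the residues of the Eisenstein series at $\rho\nu^{(l-1)/2}\otimes\dots\otimes\rho\nu^{-(l-1)/2}$.

\begin{thm}\label{main3}
Let $\Pi=\Pi(\rho,l)$, and let $P\in F[t]$ be any monic irreducible polynomial of degree $d$.
For a pair $\eta$, the following are equivalent:
\begin{enumerate}
\item $\phi_\eta\neq0$ for some $\phi\in\Pi$;
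\item $P(X)=0$ for some $X\in\cA(\eta)$;
\item there is $X\in\cA(\eta)$ such that $F[X]$ is a field of degree $d$ over $F$.
\end{enumerate}
\end{thm}

\subsection{Examples}

\begin{ex}
Let $n=4$, let $\fn$ consist of the matrices $\left(\begin{smallmatrix}0&x\\0&0\end{smallmatrix}\right)$ with $x\in M_2(F)$, and let $f$ be the trace of $x$.
Then $\cA(\eta)$ is the set of matrices whose lower left block is the identity.
For $X\in\cA(\eta)$, we have $W_2=\langle e_1,e_3+ce_2\rangle$ with $c=X_{2,1}$.
If $W_2$ is not $X$-stable, the type of $X$ has $k_1\ge3$.
Otherwise $W_3=\langle e_1,e_2,e_3\rangle$ and $Xe_2\equiv e_4\bmod W_3$, so that the type is $(2,2)$ and $\xi(X)$ depends only on $c$.
Since $N$ translates $c$ arbitrarily, we get $c_{(2,2)}(\eta)=1$.
\par

If $\pi=Z(\Delta)$ with $\Delta$ of degree $2$ and length $2$, then $\pi_\bk$ is one-dimensional for $\bk=(2,2)$ and zero otherwise.
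Theorem \ref{main2} thus recovers the known equality $\dim\pi_\eta=1$.
\end{ex}

\begin{ex}\label{ex_dioph}
Let $R\in F[t_1,\dots,t_e]$ be any polynomial.
We construct an integer $l$ and a pair $\eta_R$ for $\GL_{2l}$ such that
\begin{equation}\label{eq:dioph}
\cO\cap\cA(\eta_R)\ne\emptyset\iff R\text{ has a zero in }F^e,
\end{equation}
where $\cO$ is the class of matrices annihilated by a given irreducible quadratic polynomial.
By Theorems \ref{main1} and \ref{main3}, this condition governs $Z(\Delta)$ for $\Delta$ of degree $2$ and length $l$, and also $\Pi(\rho,l)$ for $d=2$.
\par

As in Valiant \cite{V}, write $R(t)=uT(t)^{-1}v$, where $u$ and $v$ are a constant row and column, and $T(t)$ is unitriangular with affine linear entries.
Indeed, a monomial is the corner entry of the inverse of a bidiagonal matrix, and one takes a direct sum over the monomials.
Let $T(t)$ have size $l-2$, and put
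\[
C(t)=\begin{pmatrix}T(t)&v&0\\u&0&0\\0&0&0\end{pmatrix}\in M_l(F).
\]
Its corank is $2$ if $R(t)=0$, and $1$ otherwise.
The matrices in $M_{2l}(F)$ whose lower left block is some $C(t)$ form an affine space $\cA(\eta_R)$, where $\fn$ lies in the abelian nilradical of type $(l,l)$.
\par

For $X\in\cO$, the space $V$ is a vector space over $E=F[X]$.
The kernel of the lower left block of $X$ is the largest $E$-subspace of $\langle e_1,\dots,e_l\rangle$.
So this block cannot have corank $1$.
The subspace $E\oplus F^{l-2}\oplus0$ of $E^l$ shows that corank $2$ occurs, and then every block of corank $2$ occurs by conjugation under $\GL_l(F)\times\GL_l(F)$.
This proves \eqref{eq:dioph}.
\end{ex}

\section{Additive functions}\label{sec.additive}
In this section, we formulate the expansion rule and verify it in three situations.

\subsection{Definition}
We use the following standard facts on a unipotent group in characteristic zero.
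Its algebraic subgroups are connected and have trivial first Galois cohomology.
If it acts on an affine variety, the geometric orbits are closed (\cite[Proposition 4.10]{B}), and two $F$-points which are conjugate over an extension of $F$ are conjugate over $F$.
In the local case, it follows that each orbit of $F$-points is closed, and it is homeomorphic to the corresponding coset space.
\par

We say that two pairs $\eta=(\fn,f)$ and $\xi=(\fa,\chi)$ are \emph{compatible} if $f=\chi$ on $\fn\cap\fa$.
Equivalently, $\cA(\eta)\cap\cA(\xi)\ne\emptyset$.
Put $A=\exp\fa$.
The stabilizer of $\xi$ in $N$ is $N_\xi=\exp\fn_\xi$, where
\[
\fn_\xi=\{x\in\fn\;|\;[x,\fa]\subset\Ker\chi\}.
\]
The group $N_\xi A$ is unipotent.
For compatible $\eta$ and $\xi$, we obtain a pair
\[
\eta*\xi=(\fn_\xi+\fa,\ f'),\qquad f'|_{\fn_\xi}=f|_{\fn_\xi},\quad f'|_\fa=\chi.
\]

A Lie subalgebra $\fa$ of nilpotent matrices is \emph{admissible} for $\eta$ if
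\[
[\fn,\fa]\subset\fa,\qquad[\fa,\fa]\subset\Ker f\subset\fn.
\]
In this case, let $Y=Y(\eta,\fa)$ be the affine space of $\chi\in\fa^*$ which agree with $f$ on $\fn\cap\fa$.
Each $\chi\in Y$ vanishes on $[\fa,\fa]$, and we identify it with the pair $(\fa,\chi)$.
The group $N$ acts on $Y$, and elements in the same orbit give conjugate pairs $\eta*\chi$.

\begin{defi}
A function $\mu$ from the set of pairs to $\Z_{\ge0}\cup\{\infty\}$ is \emph{additive} if it is invariant under $G$-conjugation, and if
\begin{equation}\label{eq:additive}
\mu(\eta)=\sum_{\chi\in N\bs Y(\eta,\fa)}\mu(\eta*\chi)
\end{equation}
whenever $\fa$ is admissible for $\eta$.
\end{defi}

If $\mu$ takes values in $\{0,\infty\}$, then \eqref{eq:additive} says that $\mu(\eta)\ne0$ if and only if $\mu(\eta*\chi)\ne0$ for some $\chi\in Y$.
In the three propositions below, the invariance under conjugation is clear.
We fix $\eta$ and an admissible $\fa$, and check \eqref{eq:additive}.

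\subsection{Conjugacy classes}

\begin{prop}\label{add_orbit}
Let $\cO\subset\fg$ be a $G$-conjugacy class.
Set $\mu_\cO(\eta)=\infty$ if $\cO\cap\cA(\eta)\ne\emptyset$, and $\mu_\cO(\eta)=0$ otherwise.
Then $\mu_\cO$ is additive.
\end{prop}
\begin{proof}
If $X\in\cO\cap\cA(\eta)$, then $\chi=X|_\fa$ belongs to $Y$, and $X\in\cA(\eta*\chi)$.
\par

Conversely, let $\chi\in Y$ and $X\in\cO\cap\cA(\eta*\chi)$.
For $a\in\fa$ and $x\in\fn$, we have $e^axe^{-a}\equiv x+[a,x]\bmod[\fa,\fa]$. Hence
\[
\tr(e^{-a}Xe^a\,x)=\tr(Xx)+\chi([a,x]).
\]
By the definition of $\fn_\chi$, the map $a\mapsto\chi([a,\cdot\,])$ from $\fa$ to $(\fn/\fn_\chi)^*$ is surjective.
Since $f-X|_\fn$ vanishes on $\fn_\chi$, it is the image of some $a\in\fa$.
Then $e^{-a}Xe^a\in\cO\cap\cA(\eta)$.
\end{proof}

\subsection{Smooth representations}
We use the localization theorem of Bernstein--Zelevinsky \cite[6.9, 6.15]{BZ1} in the following form.
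Let a $p$-adic algebraic group act on the points of a variety, and let $\cF$ be an equivariant $l$-sheaf on a stable open subset.
If the space of compactly supported sections of $\cF$ over each orbit has no nonzero invariant functional, then the same holds over the whole open subset.

\begin{prop}\label{add_local}
In the local case, the function $\eta\mapsto\dim\pi_\eta$ is additive for every smooth representation $\pi$ of $G$.
\end{prop}
\begin{proof}
The group $NA$ normalizes $N\cap A$ and fixes the restriction of $\psi_f$ to it.
Hence it acts on $\sigma=\pi_{N\cap A,\psi_f}$, and $A$ acts through the vector group $\fa/[\fa,\fa]$.
The Fourier transform makes $\sigma$ a non-degenerate $C_c^\infty(Y)$-module.
By \cite[1.14]{BZ1}, we have $\sigma=\Gamma_c(Y,\cF)$ for an $N$-equivariant $l$-sheaf $\cF$ on $Y$, whose stalk at $\chi$ is $\pi_{A,\psi_\chi}$.
\par

For an $N$-stable locally closed subset $Y'\subset Y$, put $C(Y')=\Gamma_c(Y',\cF)_{N,\psi_f}$.
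Then $C(Y)=\pi_\eta$.
Over the orbit $N\chi$, the space of compactly supported sections is compactly induced from the representation $\pi_{A,\psi_\chi}$ of $N_\chi$.
Since $N$ and $N_\chi$ are unimodular, Frobenius reciprocity gives
\[
C(N\chi)\cong(\pi_{A,\psi_\chi})_{N_\chi,\psi_f}=\pi_{\eta*\chi}.
\]
Let $Y'$ be a finite union of orbits. As each orbit is closed, we have an exact sequence
\[
C(Y\setminus Y')\to\pi_\eta\to\bigoplus_{\chi\in N\bs Y'}\pi_{\eta*\chi}\to0.
\]
Thus $\dim\pi_\eta$ is at least the right-hand side of \eqref{eq:additive}, and we may assume that the latter is finite.
Take $Y'$ to be the union of the finitely many orbits with $\pi_{\eta*\chi}\ne0$.
The localization theorem, applied to $\cF$ with the action twisted by $\psi_f^{-1}$, shows that $C(Y\setminus Y')=0$.
This gives the equality.
\end{proof}

\subsection{Automorphic forms}

\begin{prop}\label{add_global}
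In the global case, let $\Pi$ be a set of automorphic forms on $\GL_n(\A)$.
Set $\mu_\Pi(\eta)=\infty$ if $\phi_\eta\neq0$ for some $\phi\in\Pi$, and $\mu_\Pi(\eta)=0$ otherwise.
Then $\mu_\Pi$ is additive.
\end{prop}
\begin{proof}
It suffices to treat a single form $\phi$.
Let $\phi'$ be its coefficient with respect to $(\fn\cap\fa,f|_{\fn\cap\fa})$.
The function $a\mapsto\phi'(ag)$ descends to a smooth function on the compact abelian group $[A/[A,A]]$.
Its Fourier expansion gives
\[
\phi'(g)=\sum_{\chi\in Y}\phi_\chi(g),
\]
and the sum converges absolutely, uniformly for $g$ in a compact set.
We have $\phi_\chi(\gamma g)=\phi_{\gamma^{-1}\chi}(g)$ for $\gamma\in N(F)$.
Integrating over the compact space $[N]$ and unfolding, we obtain
\begin{equation}\label{eq:unfold}
\phi_\eta(g)=\sum_{\chi\in N(F)\bs Y}\int_{N_\chi(\A)\bs N(\A)}\phi_{\eta*\chi}(ug)\psi_f(u)^{-1}du,
\end{equation}
where the sum and the integrals together converge absolutely.
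In particular, if $\phi_\eta\ne0$, then $\phi_{\eta*\chi}\ne0$ for some $\chi$.
\par

Now suppose that $\phi_\eta=0$, and fix $g\in\GL_n(\A)$.
For each representative $\chi$, push forward the complex measure $\phi_{\eta*\chi}(ug)\psi_f(u)^{-1}du$ by the continuous injection
\[
N_\chi(\A)\bs N(\A)\to\fa^*\otimes_F\A,\qquad u\mapsto u^{-1}\chi.
\]
We get a measure $\omega_\chi$ carried by the $\sigma$-compact set $N(\A)\chi$.
The sum $\omega=\sum_\chi\omega_\chi$ has finite total variation.
For $x\in\fa\otimes_F\A$, we have
\[
\phi_{\eta*\chi}(ue^xg)=\psi\bigl((u^{-1}\chi)(x)\bigr)\phi_{\eta*\chi}(ug).
\]
By \eqref{eq:unfold}, the Fourier transform of $\omega$ is therefore $x\mapsto\phi_\eta(e^xg)$, which is zero.
Hence $\omega=0$.
\par

The sets $N(\A)\chi$ for distinct representatives are disjoint, because rational points which are conjugate over a completion of $F$ are conjugate over $F$.
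So $\omega_\chi=0$ for each $\chi$.
By the injectivity, the continuous function $u\mapsto\phi_{\eta*\chi}(ug)$ vanishes almost everywhere, and hence everywhere.
As $g$ was arbitrary, $\phi_{\eta*\chi}=0$.
\end{proof}

\section{The Krylov decomposition}\label{sec.krylov}
In this section, we express any additive function through its values at the pairs $w_\bk$.

\subsection{Truncated flags}
For $X\in\fg$ and $0\le i\le n-1$, set
\[
\fa_i(X)=\{x\in\fg\;|\;xV\subset W_i,\ xW_j\subset W_{j-1}\text{ for }1\le j\le i\},
\qquad\xi_i(X)=(\fa_i(X),X|_{\fa_i(X)}).
\]
In a basis adapted to the Krylov flag, $\fa_i(X)$ consists of the strictly upper triangular matrices supported on the first $i$ rows.
Thus $\xi_i(X)$ is a restriction of $\xi(X)$, and in particular it is a pair.
We have $\fa_0(X)=0$ and $\xi_{n-1}(X)=\xi(X)$, and each map $\xi_i$ is $B$-equivariant.

\begin{lem}\label{fiber}
Let $\xi=\xi_i(X)=(\fa,\chi)$.
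\begin{enumerate}
\item For $X'\in\fg$, we have $\xi_i(X')=\xi$ if and only if $X'\in\cA(\xi)$.
In this case, $W_j(X')=W_j(X)$ for all $j\le i+1$.
\item If $i\le n-2$, then $\fa'=\fa_{i+1}(X)$ depends only on $\xi$.
It contains $\fa$ and satisfies $[\fa',\fa']\subset\Ker\chi\subset\fa$.
\item If $i\le n-2$, the pairs $\xi_{i+1}(X')$ with $\xi_i(X')=\xi$ are exactly the $(\fa',\chi')$ with $\chi'\in(\fa')^*$ extending $\chi$.
\end{enumerate}
\end{lem}
\begin{proof}
The ``only if'' part of (1) is clear.
The orthogonal complement of $\fa$ for the trace form is the stabilizer in $\fg$ of $W_1\subset\dots\subset W_i$.
So $X'\in\cA(\xi)$ means that $(X'-X)W_j\subset W_j$ for $j\le i$.
In this case $W_j+X'W_j=W_j+XW_j$ for $j\le i$, and \eqref{eq:krylov} produces the same spaces $W_1,\dots,W_{i+1}$ for $X$ and $X'$.
This proves (1) and the first assertion of (2).
\par

The product of two strictly upper triangular matrices supported on the first $i+1$ rows is supported on the first $i$ rows.
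Hence $[\fa',\fa']\subset\fa$, and $\chi$ vanishes there since $\xi_{i+1}(X)$ is a pair.
This proves (2).
Finally, any extension $\chi'$ of $\chi$ equals $X'|_{\fa'}$ for some $X'\in\cA(\xi)$, so that (3) follows from (1).
\end{proof}

\subsection{Decomposition of additive functions}

\begin{prop}[The Krylov decomposition]\label{decomp}
Let $\eta=(\fn,f)$ be a pair with $\fn\subset\fu$. Then every additive function $\mu$ satisfies
\[
\mu(\eta)=\sum_\bk c_\bk(\eta)\mu(w_\bk).
\]
\end{prop}
\begin{proof}
Put $\Xi_i=\xi_i(\cA(\eta))$.
By Lemma \ref{fiber} (1), this is the set of elements of $\xi_i(\fg)$ which are compatible with $\eta$, and $\xi_{i+1}(X)\mapsto\xi_i(X)$ is a well-defined map $\Xi_{i+1}\to\Xi_i$.
Since $N\subset B$, the group $N$ acts on these sets, and the map is equivariant.
We show by induction on $i$ that
\begin{equation}\label{eq:step}
\mu(\eta)=\sum_{\xi\in N\bs\Xi_i}\mu(\eta*\xi).
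\end{equation}
For $i=0$, there is a single term, and it is $\mu(\eta)$.
\par

Let $i\le n-2$ and $\xi=(\fa,\chi)\in\Xi_i$, and let $\fa'$ be as in Lemma \ref{fiber} (2).
Since $\fa'$ is determined by $\xi$ in a $B$-equivariant way, it is normalized by $N_\xi$.
Together with Lemma \ref{fiber} (2), this shows that $\fa'$ is admissible for $\eta*\xi$.
From $[\fa',\fa]\subset\Ker\chi$ we get $\fn\cap\fa'\subset\fn_\xi$, and hence
\[
(\fn_\xi+\fa)\cap\fa'=(\fn\cap\fa')+\fa.
\]
Therefore $Y(\eta*\xi,\fa')$ consists of the extensions of $\chi$ to $\fa'$ which are compatible with $\eta$.
By Lemma \ref{fiber} (3), it is the fiber of $\Xi_{i+1}\to\Xi_i$ over $\xi$.
\par

The group $A=\exp\fa$ acts trivially on this fiber, because $[\fa,\fa']\subset\Ker\chi$.
So the orbits of $N_\xi A$ on it are those of $N_\xi$.
The stabilizer in $N_\xi A$ of an element $\xi'$ of the fiber is $N_{\xi'}A$, whence $(\eta*\xi)*\xi'=\eta*\xi'$.
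The additivity now gives
\[
\mu(\eta*\xi)=\sum_{\xi'}\mu(\eta*\xi'),
\]
where $\xi'$ runs over the $N_\xi$-orbits in the fiber.
Summing over $\xi\in N\bs\Xi_i$, we obtain \eqref{eq:step} for $i+1$.
\par

Finally, let $\xi=\xi(X)\in\Xi_{n-1}$, with $X$ of type $\bk$.
A nilpotent matrix normalizing $\fu_X$ belongs to $\fu_X$, so that $\eta*\xi=\xi$.
This pair is conjugate to $w_\bk$, and \eqref{eq:step} for $i=n-1$ is the desired formula.
\end{proof}

\begin{cor}\label{compare}
Let $\mu$ and $\mu'$ be additive functions.
Suppose that $\mu(w_\bk)\ne0$ implies $\mu'(w_\bk)\ne0$ for every $\bk$.
Then $\mu(\eta)\ne0$ implies $\mu'(\eta)\ne0$ for every pair $\eta$.
\end{cor}
\begin{proof}
Conjugate $\fn$ into $\fu$, and apply Proposition \ref{decomp} to $\mu$ and $\mu'$.
\end{proof}

\section{Proof of the main theorems: the local case}\label{sec.local}
For a multisegment $\mm=\Delta_1+\dots+\Delta_r$ and a composition $\bk=(k_1,\dots,k_s)$, let $\cM(\mm,\bk)$ be the set of $r\times s$ matrices $M$ with entries in $\{0,1\}$ such that
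\[
\sum_{j=1}^sM_{i,j}=l_i\quad(1\le i\le r),\qquad\sum_{i=1}^rd_iM_{i,j}=k_j\quad(1\le j\le s).
\]
We show that this set controls both $\cO_\pi$ and $\pi$ at $w_\bk$.

\subsection{Filtrations with cyclic quotients}
The next lemma holds over any $F$.

\begin{lem}\label{cyclic}
Let $X\in\fg$, and regard $V$ as an $F[t]$-module via $X$.
The conjugacy class of $X$ meets $\cA(w_\bk)$ if and only if there are submodules $0=V_0\subset\dots\subset V_s=V$ such that $V_j/V_{j-1}$ is cyclic of dimension $k_j$ for every $j$.
\end{lem}
\begin{proof}
An element of $\cA(w_\bk)$ is block upper triangular of type $\bk$, and the first basis vector of each block is cyclic for that block.
Conversely, given the $V_j$, choose $v_j\in V_j$ generating $V_j/V_{j-1}$.
The matrix of $X$ in the basis
\[
v_1,Xv_1,\dots,X^{k_1-1}v_1,\ \dots,\ v_s,Xv_s,\dots,X^{k_s-1}v_s
\]
belongs to $\cA(w_\bk)$.
\end{proof}

\begin{cor}\label{orbit_w}
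For $\pi=Z(\mm)$, the class $\cO_\pi$ meets $\cA(w_\bk)$ if and only if $\cM(\mm,\bk)\ne\emptyset$.
\end{cor}
\begin{proof}
The module defining $\cO_\pi$ is semisimple, and a semisimple $F[t]$-module of finite length is cyclic exactly when it is multiplicity free.
For a filtration as in Lemma \ref{cyclic}, the multiplicities of $F[t]/(P_i)$ in $V_j/V_{j-1}$ therefore form an element of $\cM(\mm,\bk)$.
Every element arises in this way, from a direct sum decomposition.
\end{proof}

\subsection{Degenerate Whittaker models of $Z(\mm)$}
Two segments are \emph{linked} if their union is a segment and neither contains the other.
An \emph{elementary operation} on a multisegment replaces two linked segments by their union and their intersection; empty segments are always discarded.
We write $\mm'<\mm$ if $\mm'$ is obtained from $\mm$ by one or more such operations.
For $S\subset\{1,\dots,r\}$, let $\mm^S$ be obtained from $\mm$ by removing the end of $\Delta_i$ for each $i\in S$.
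We need the following results.
\begin{itemize}
\item The classes of the $\zeta(\mm)$ form a basis of the Grothendieck group of representations of finite length, and
\begin{equation}\label{eq:triangular}
Z(\mm)=\zeta(\mm)+\sum_{\mm'<\mm}z_{\mm,\mm'}\,\zeta(\mm')
\end{equation}
for some integers $z_{\mm,\mm'}$ (\cite[7.1, 7.5]{Z}).
\item The $k$-th Bernstein--Zelevinsky derivative $\pi\mapsto\pi^{(k)}$ is exact and preserves finite length. In the Grothendieck group,
\begin{equation}\label{eq:leibniz}
\zeta(\mm)^{(k)}=\sum_S\zeta(\mm^S),
\end{equation}
where $S$ runs over the subsets with $\sum_{i\in S}d_i=k$ (\cite[3.2, 4.5]{BZ2}, \cite[3.5]{Z}).
\end{itemize}
By the definition of the derivatives, $\pi_\bk\cong(\pi^{(k_s)})_{\bk'}$ as vector spaces, where $\bk'=(k_1,\dots,k_{s-1})$.
Iterating \eqref{eq:leibniz}, we get
\begin{equation}\label{eq:standard}
\dim\zeta(\mm)_\bk=\#\cM(\mm,\bk).
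\end{equation}
Together with \eqref{eq:triangular}, this computes the numbers $\dim Z(\mm)_\bk$ in Theorem \ref{main2}.
It remains to see when the resulting signed sum is nonzero.
Put $Q(\mm)=\sum_il_i^2$.

\begin{lem}\label{monotone}
Suppose that $\mm'<\mm$.
\begin{enumerate}
\item We have $Q(\mm')>Q(\mm)$.
\item If $\cM(\mm',\bk)\ne\emptyset$, then $\cM(\mm,\bk)\ne\emptyset$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that there is a single elementary operation.
It replaces two segments of the same degree and of lengths $l\ge l'$ by segments of lengths $l+c$ and $l'-c$, with $c\ge1$.
This gives (1).
\par

Let $M\in\cM(\mm',\bk)$, and adjoin a zero row for the intersection if $l'=c$.
There are at least $(l+c)-(l'-c)\ge c$ columns in which the row of the union has $1$ and the row of the intersection has $0$.
Exchanging these two entries in $c$ such columns gives an element of $\cM(\mm,\bk)$.
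\end{proof}

We call $S\subset\{1,\dots,r\}$ \emph{good} if $l_j<l_i$ holds whenever $i\in S$, $j\notin S$, $\rho_j\cong\rho_i$ and $b_j=b_i-1$.

\begin{lem}\label{good}
If $\cM(\mm,\bk)\ne\emptyset$, then it has an element $M$ such that $S=\{i\;|\;M_{i,s}=1\}$ is good.
\end{lem}
\begin{proof}
We use the interchanges of Ryser \cite{R}.
Choose $M$ so that $\sum_{i\in S}b_i$ is minimal.
Suppose that $i\in S$ and $j\notin S$ satisfy $\rho_j\cong\rho_i$, $b_j=b_i-1$ and $l_j\ge l_i$.
In the first $s-1$ columns, the $j$-th row has $l_j$ ones, whereas the $i$-th row has $l_i-1$.
So there is $h<s$ with $M_{j,h}=1$ and $M_{i,h}=0$.
Exchange the entries of these two rows in the columns $h$ and $s$.
Since $d_i=d_j$, the new matrix belongs to $\cM(\mm,\bk)$.
It has $j$ in place of $i$ in $S$, which contradicts the minimality.
\end{proof}

\begin{lem}\label{nocancel}
Let $S$ be good, and let $\mm'<\mm$.
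Then $(\mm')^{S'}\ne\mm^S$ for every $S'$.
\end{lem}
\begin{proof}
Suppose that $(\mm')^{S'}=\mm^S$.
Since $\mm$ and $\mm'$ have the same cuspidal support, the ends removed from them form the same multiset.
For a cuspidal representation $\sigma$, let $c_\sigma$ be its multiplicity in this multiset.
Let $L_\sigma$ be the list of the segments of $\mm^S$ with end $\sigma\nu^{-1}$, together with infinitely many empty segments.
Each of $\mm$ and $\mm'$ is obtained from $\mm^S$ by choosing, for every $\sigma$, exactly $c_\sigma$ members of $L_\sigma$ and adding $\sigma$ to them.
\par

For $\mm$, the chosen members have lengths $l_i-1$, where $i\in S$ and $\Delta_i$ has end $\sigma$.
The non-empty members which are not chosen are the $\Delta_j$ with $j\notin S$ and with end $\sigma\nu^{-1}$.
As $S$ is good, $l_j\le l_i-1$ for all such $i$ and $j$.
In other words, $\mm$ arises by choosing $c_\sigma$ longest members of each list.
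Lengthening a segment of length $l$ increases $Q$ by $2l+1$, so that $Q(\mm')\le Q(\mm)$.
This contradicts Lemma \ref{monotone} (1).
\end{proof}

\begin{prop}\label{whittaker}
We have $Z(\mm)_\bk\ne0$ if and only if $\cM(\mm,\bk)\ne\emptyset$.
\end{prop}
\begin{proof}
The ``only if'' part follows from \eqref{eq:standard} and the exactness.
We prove the converse by induction on $s$, starting from the trivial case $s=n=0$.
Take $M$ and $S$ as in Lemma \ref{good}.
Apply the $k_s$-th derivative to \eqref{eq:triangular}, and expand it by \eqref{eq:leibniz}.
The basis element $\zeta(\mm^S)$ occurs in $\zeta(\mm)^{(k_s)}$ with a positive coefficient.
By Lemma \ref{nocancel}, it does not occur in $\zeta(\mm')^{(k_s)}$ for any $\mm'<\mm$.
Hence its coefficient in $Z(\mm)^{(k_s)}$ is nonzero.
\par

It follows that $Z(\mm)^{(k_s)}$ has an irreducible subquotient $Z(\mm_1)$ whose expansion \eqref{eq:triangular} involves $\zeta(\mm^S)$.
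Thus $\mm^S\le\mm_1$.
Deleting the last column of $M$, and then the zero rows, we get an element of $\cM(\mm^S,\bk')$.
By Lemma \ref{monotone} (2), the set $\cM(\mm_1,\bk')$ is non-empty.
The inductive hypothesis gives $Z(\mm_1)_{\bk'}\ne0$, and hence $Z(\mm)_\bk\ne0$ by the exactness.
\end{proof}

\subsection{Proofs of Theorems \ref{main1} and \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main1}]
The functions $\eta\mapsto\dim\pi_\eta$ and $\mu_{\cO_\pi}$ are additive by Propositions \ref{add_local} and \ref{add_orbit}.
By Proposition \ref{whittaker} and Corollary \ref{orbit_w}, they are nonzero at the same pairs $w_\bk$.
Corollary \ref{compare}, used in both directions, proves (1).
\par

For (2), we use Kirillov's theory for smooth representations of $N$ (see \cite{vD}, \cite{Mat}).
Let $\ell\in\cO_\tau$, and let $\fh\subset\fn$ be a polarization at $\ell$, with $H=\exp\fh$.
Then $\tau\cong\Ind_H^N(\psi_{\ell|_\fh})$, where the smooth induction coincides with the compact one.
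Moreover, every element of $\fn^*$ which agrees with $\ell$ on $\fh$ lies in $\cO_\tau$.
By Frobenius reciprocity, $\Hom_N(\pi,\tau)$ is dual to $\pi_{(\fh,\ell|_\fh)}$.
By (1), it is nonzero if and only if $X|_\fh=\ell|_\fh$ for some $X\in\cO_\pi$.
Such an $X$ satisfies $X|_\fn\in\cO_\tau$.
Conversely, if $X\in\cO_\pi$ and $X|_\fn\in\cO_\tau$, then an $N$-conjugate of $X$ restricts to $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The formula follows from Propositions \ref{add_local} and \ref{decomp}.
By \eqref{eq:standard} and Proposition \ref{whittaker}, the spaces $Z(\mm)_\bk$ and $\zeta(\mm)_\bk$ are finite dimensional, and they are nonzero for the same $\bk$.
This gives the last assertion.
\end{proof}

\subsection{Comparison with the wave front orbit}
For $\pi=Z(\mm)$, let $\lambda$ be the partition of $n$ whose transpose has the parts $l_i$, each repeated $d_i$ times.
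The nilpotent class $\cN_\pi$ with Jordan type $\lambda$ is the wave front orbit of $\pi$ (\cite[II.2]{MW1}).

\begin{cor}\label{cor_nilp}
If $\pi_\eta\ne0$, then $\cN_\pi\cap\cA(\eta)\ne\emptyset$.
The converse holds for all pairs $\eta$ if and only if $d_1=\dots=d_r=1$.
\end{cor}
\begin{proof}
By the Green--Klein theorem (see \cite{Fu}), a module of finite length over a discrete valuation ring has a submodule of given type and cotype exactly when the corresponding Littlewood--Richardson coefficient is nonzero.
With Pieri's rule and Lemma \ref{cyclic}, this shows that $\cN_\pi$ meets $\cA(w_\bk)$ if and only if there is a semistandard tableau of shape $\lambda$ and weight $\bk$.
This means that $\lambda$ dominates the decreasing rearrangement of $\bk$.
By the Gale--Ryser theorem \cite{R}, it is equivalent to the existence of a matrix of zeros and ones with row sums ${}^t\lambda$ and column sums $\bk$.
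\par

An element of $\cM(\mm,\bk)$ gives such a matrix when its $i$-th row is repeated $d_i$ times.
If all $d_i$ equal $1$, the two conditions coincide.
Corollary \ref{compare} now gives the first assertion and the ``if'' part.
If some $d_i>1$, then the converse fails for $\eta=w_{(1,\dots,1)}$.
\end{proof}

\section{Proof of the main theorems: the global case}\label{sec.global}
Let $F$ be a number field and $\Pi=\Pi(\rho,l)$.
The following lemma is essentially contained in \cite{JL}. We include a short proof.

\begin{lem}\label{speh}
We have $\mu_\Pi(w_\bk)\ne0$ if and only if $\bk=(d,\dots,d)$.
\end{lem}
\begin{proof}
Suppose that $\phi_{w_\bk}(g)\ne0$ for some $\phi\in\Pi$ and $g\in\GL_n(\A)$.
This coefficient factors through the constant term along the standard parabolic subgroup of type $\bk$.
For Eisenstein series with cuspidal data on $\GL_d\times\dots\times\GL_d$, and hence for their residues, this constant term vanishes unless $d$ divides every $k_j$ (\cite[II.1.7]{MW3}).
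\par

Choose a finite place $v$ at which $\rho$ and $\Pi$ are unramified, and write $\rho_v=\chi_1\times\dots\times\chi_d$.
A comparison of Satake parameters shows that $\Pi_v$ is the unramified subquotient of
\[
(\chi_1\circ{\det}_{\GL_l})\times\dots\times(\chi_d\circ{\det}_{\GL_l}).
\]
After translating $\phi$, we may assume that $g_v=1$.
Then $\phi'\mapsto\phi'_{w_\bk}(g)$ is a nonzero $(U(F_v),\psi_{f_\bk})$-equivariant functional on $\Pi$.
Since $\Pi$ is a direct sum of copies of $\Pi_v$ as a representation of $\GL_n(F_v)$, we get $(\Pi_v)_\bk\ne0$.
The above product has $d$ factors, each attached to a segment of degree one, so \eqref{eq:standard} forces $k_j\le d$ for all $j$.
Hence $\bk=(d,\dots,d)$.
\par

Finally, $\mu_\Pi$ is nonzero at the pair $(0,0)$.
By Propositions \ref{add_global} and \ref{decomp}, it is nonzero at some $w_\bk$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
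The matrices annihilated by $P$ form a single conjugacy class $\cO$, whose module is $(F[t]/(P))^{\oplus l}$.
By Lemma \ref{cyclic}, we have $\mu_\cO(w_\bk)\ne0$ if and only if $\bk=(d,\dots,d)$.
The functions $\mu_\cO$ and $\mu_\Pi$ are additive by Propositions \ref{add_orbit} and \ref{add_global}.
So Lemma \ref{speh} and Corollary \ref{compare} show that (1) and (2) are equivalent.
Since this holds for every $P$, they are also equivalent to (3).
\end{proof}

\begin{rem}
The condition in Theorem \ref{main3} is not implied by the non-vanishing of the twisted Jacquet modules at all finite places, and the obstruction can be a failure of the Hasse principle.
Take $F=\Q$, $d=2$ and $R=3t_1^3+4t_2^3+5$ in Example \ref{ex_dioph}.
By Selmer \cite{S}, this polynomial has a zero over every $\Q_p$, but none over $\Q$.
Hence $\phi_{\eta_R}=0$ for all $\phi\in\Pi=\Pi(\rho,l)$.
On the other hand, $(\Pi_p)_{(2,\dots,2)}\ne0$ for every $p$ by Lemma \ref{speh}.
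Over $\Q_p$, the class $\cO$ in \eqref{eq:dioph} meets $\cA(w_\bk)$ only for $\bk=(2,\dots,2)$, and it meets $\cA(\eta_R)$.
Corollary \ref{compare} then gives $(\Pi_p)_{\eta_R}\ne0$ for every prime $p$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BZ1}
I.~N.~Bernstein and A.~V.~Zelevinsky,
\emph{Representations of the group $\GL(n,F)$ where $F$ is a non-archimedean local field}.
Russian Math. Surveys \textbf{31} (1976), no.~3, 1--68.

\bibitem{BZ2}
I.~N.~Bernstein and A.~V.~Zelevinsky,
\emph{Induced representations of reductive $\mathfrak p$-adic groups. I}.
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 441--472.

\bibitem{B}
A.~Borel,
\emph{Linear algebraic groups}. Second edition.
Graduate Texts in Mathematics \textbf{126}, Springer, 1991.

\bibitem{D}
T.~Deng,
\emph{A degenerate Whittaker criterion for $\GL_{2n}$}.
Preprint, arXiv:2607.01598.

\bibitem{vD}
G.~van Dijk,
\emph{Smooth and admissible representations of $p$-adic unipotent groups}.
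Compositio Math. \textbf{37} (1978), 77--101.

\bibitem{Fu}
W.~Fulton,
\emph{Eigenvalues, invariant factors, highest weights, and Schubert calculus}.
Bull. Amer. Math. Soc. \textbf{37} (2000), 209--249.

\bibitem{Gi}
D.~Ginzburg,
\emph{Certain conjectures relating unipotent orbits to automorphic representations}.
Israel J. Math. \textbf{151} (2006), 323--355.

\bibitem{GRS}
D.~Ginzburg, S.~Rallis and D.~Soudry,
\emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}.
World Scientific, 2011.

\bibitem{GGS}
R.~Gomez, D.~Gourevitch and S.~Sahi,
\emph{Generalized and degenerate Whittaker models}.
Compos. Math. \textbf{153} (2017), 223--256.

\bibitem{GGKPS}
D.~Gourevitch, H.~P.~A.~Gustafsson, A.~Kleinschmidt, D.~Persson and S.~Sahi,
\emph{A reduction principle for Fourier coefficients of automorphic forms}.
Math. Z. \textbf{300} (2022), 2679--2717.

\bibitem{HV}
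C.~Harshitha and C.~G.~Venketasubramanian,
\emph{Structure of twisted Jacquet modules of principal series representations of $\GL_{2n}(F)$}.
Preprint, arXiv:2512.24737.

\bibitem{JL}
D.~Jiang and B.~Liu,
\emph{On Fourier coefficients of automorphic forms of $\GL(n)$}.
Int. Math. Res. Not. (2013), no.~17, 4029--4071.

\bibitem{Ka}
T.~Kailath,
\emph{Linear systems}. Prentice-Hall, 1980.

\bibitem{LP}
D.~Liu and D.~Prasad,
\emph{Restricting representations of finite and $p$-adic reductive groups to unipotent subgroups}.
Preprint, arXiv:2611.39867.

\bibitem{Mat}
N.~Matringe,
\emph{Distinction for unipotent $p$-adic groups}.
Bull. Iranian Math. Soc. \textbf{46} (2020), 1571--1582.

\bibitem{MW1}
C.~M{\oe}glin and J.-L.~Waldspurger,
\emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}.
Math. Z. \textbf{196} (1987), 427--452.

\bibitem{MW2}
C.~M{\oe}glin and J.-L.~Waldspurger,
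\emph{Le spectre r\'esiduel de $\GL(n)$}.
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 605--674.

\bibitem{MW3}
C.~M{\oe}glin and J.-L.~Waldspurger,
\emph{Spectral decomposition and Eisenstein series}.
Cambridge Tracts in Mathematics \textbf{113}, Cambridge University Press, 1995.

\bibitem{R}
H.~J.~Ryser,
\emph{Combinatorial properties of matrices of zeros and ones}.
Canad. J. Math. \textbf{9} (1957), 371--377.

\bibitem{S}
E.~S.~Selmer,
\emph{The Diophantine equation $ax^3+by^3+cz^3=0$}.
Acta Math. \textbf{85} (1951), 203--362.

\bibitem{Ts}
E.~Tsiokos,
\emph{On Fourier coefficients of $\GL(n)$-automorphic functions over number fields}.
Preprint, arXiv:1711.11545.

\bibitem{V}
L.~G.~Valiant,
\emph{Completeness classes in algebra}.
Proceedings of the 11th ACM Symposium on Theory of Computing (1979), 249--261.

\bibitem{Z}
A.~V.~Zelevinsky,
\emph{Induced representations of reductive $\mathfrak p$-adic groups. II. On irreducible representations of $\GL(n)$}.
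Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{13} (1980), 165--210.

\end{thebibliography}
\end{document}
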